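\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\DD{{\mathbb D}}
\newcommand\GG{{\mathcal G}}
\newcommand\NN{{\mathcal N}}
\newcommand\ZZ{{\mathcal Z}}
\newcommand\bG{{\mathbf G}}
\newcommand\eps{\varepsilon}
\newcommand\dbar{\overline\partial}
\newcommand\pr{\mathrm{pr}}
\newcommand\dist{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Natural Function Algebras and Dyadic Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact metrizable space $X$ is \emph{rigid} iff $C(X)$ is the only
uniform algebra with maximal ideal space $X$. By a theorem of \v Silov,
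totally disconnected spaces are rigid. We determine all the rigid spaces,
with no restriction on dimension: $X$ fails to be rigid iff there is a
non-constant map from the dyadic rationals of $[0,1]$ into $X$ whose
increments over the dyadic intervals of length $2^{-j}$ tend uniformly
to $0$. In particular, no tree-like continuum is rigid, while there are rigid
continua of every positive dimension, and rigid continua of trivial shape.
\end{abstract}

\section{Introduction}
\label{sec-intro}

Throughout, $X$ is a non-empty compact metrizable space and $d$ is a
compatible metric. A \emph{continuum} is such a space which is connected
and has more than one point.

\begin{definition}
A \emph{uniform algebra} on $X$ is a uniformly closed subalgebra $A$ of
$C(X)=C(X,\CC)$ which contains the constants and separates points.
$A$ is \emph{natural} iff every character of $A$ is evaluation at a point
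of $X$. The space $X$ is \emph{rigid} iff $C(X)$ is the only natural uniform
algebra on $X$.
\end{definition}

So the non-rigid spaces are exactly the metrizable maximal ideal spaces of
non-trivial uniform algebras. Our aim is to describe these spaces
topologically.

If naturality is dropped, the answer is due to Rudin \cite{Ru1,Ru2}:
$C(X)$ is the only uniform algebra on $X$ iff $X$ is countable. For natural
algebras, \v Silov's idempotent theorem \cite{Si} shows that totally
disconnected spaces are rigid, and in 1957 Gelfand \cite{Ge} asked whether
$[0,1]$ is rigid. The positive results on his question assume more about the
algebra, such as strong regularity (Wilken \cite{Wi}; see \cite{FS} for a
survey and extensions). On the negative side, Swiss cheeses give non-rigid
spaces of dimension one, and the closest result that we know in the
literature is:

\begin{theorem}[Izzo \cite{Iz}]
There is a non-rigid space of dimension one whose first integral \v Cech
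cohomology group vanishes.
\end{theorem}

Izzo records Gelfand's question as open, and asks more generally whether
every compact plane set with empty interior and connected complement is
rigid. We shall decide the question of rigidity for every $X$, by means of
the following weakening of the notion of a path.

\begin{definition}
Let $\DD_j=\{k2^{-j}:0\le k\le2^j\}$ and $\DD=\bigcup_j\DD_j$.
A \emph{link of order $j$} is a pair of consecutive elements of $\DD_j$.
A \emph{dyadic path} in $X$ from $x$ to $y$ is a map $\varphi:\DD\to X$
with $\varphi(0)=x$, $\varphi(1)=y$, and
\[
\lim_{j\to\infty}\ \max\{d(\varphi(s),\varphi(t)):
\{s,t\}\mbox{ is a link of order }j\}=0 .
\]
\end{definition}

These maxima need not be summable, and $\varphi$ need not be continuous.

\begin{theorem}
\label{thm-main}
$X$ is rigid iff every dyadic path in $X$ is constant.
\end{theorem}

Of course an arc contains a non-constant dyadic path, so the questions of
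Gelfand and Izzo have negative answers. But the dividing line is not given by
arcs, or by dimension, or by shape:

\begin{corollary}
\label{cor-main}
\begin{enumerate}
\item No tree-like continuum is rigid. In particular, the pseudo-arc is not.
\item There are rigid continua of each dimension $1,2,\ldots,\infty$.
\item There is a rigid continuum of trivial shape.
\end{enumerate}
\end{corollary}

Dyadic paths resemble the generalized paths of Krasinkiewicz and Minc
\cite{KM} and the refinements of chains studied by Plaut \cite{Pl}. In those
theories a chain may be changed by inserting and deleting points, whereas
the chains $\varphi|\DD_j$ arise from each other by insertions alone.
The difference matters: in a continuum of trivial shape, any two points are
joinable in the sense of \cite{KM}, so by (3) joinability does not
characterize the non-rigid spaces.

Section \ref{sec-basic} reduces Theorem \ref{thm-main} to two statements.
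The first constructs an algebra from a dyadic path, and is proved in Section
\ref{sec-alg}. The second extracts a dyadic path from an annihilating
measure; it is proved in Section \ref{sec-meas}, using an approximation lemma
from Section \ref{sec-berg}. Section \ref{sec-ex} contains the proof of
Corollary \ref{cor-main} and some open questions. For standard facts on
uniform algebras, see \cite{Ga}.

\section{Basic Reductions}
\label{sec-basic}

By uniform continuity, a continuous image of a dyadic path is a dyadic path;
in particular, the notion does not depend on $d$. A non-constant dyadic path
takes different values at the ends of some link. Restricting to the interval
between them and rescaling, we get a dyadic path with distinct endpoints.
We shall produce dyadic paths as follows.

\begin{lemma}
\label{lem-get-path}
Let $Y$ be a set, let $\xi:Y\to X$, and let $E_1,E_2,\ldots$ be reflexive
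relations on $Y$ such that:
\begin{enumerate}
\item $\sup\{d(\xi(a),\xi(b)):(a,b)\in E_n\}\to0$.
\item Each pair in $E_n$ can be derived from pairs in $E_{n+1}$ by finitely
many uses of the rule: from $(a,b)$ and $(b,c)$, derive $(a,c)$, provided
that $(a,c)\in E_n$.
\end{enumerate}
If $(a,b)\in E_1$, then there is a dyadic path from $\xi(a)$ to $\xi(b)$.
\end{lemma}

\begin{proof}
By reflexivity, we may assume that each derivation uses the rule at least
once. Label $[0,1]$ by $(a,b)$, and follow a derivation of this pair
backwards, bisecting an interval at each use of the rule and labelling its
halves by the two premises. On reaching the pairs from $E_2$, continue with
their derivations from $E_3$, and so on. This labels all dyadic intervals,
and thereby assigns a point of $Y$ to each point of $\DD$. For each $m$, all
but finitely many labels lie in $\bigcup_{n\ge m}E_n$. Now compose with $\xi$.
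\end{proof}

One half of Theorem \ref{thm-main} holds in a stronger form, which places the
two endpoints in the same Gleason part:

\begin{theorem}
\label{thm-build}
If there is a dyadic path in $X$ from $x$ to $y\ne x$, and $c>0$, then there
is a natural uniform algebra $A$ on $X$ such that $|f(x)-f(y)|\le c\|f\|$ for
all $f\in A$.
\end{theorem}

For the other half, let $A$ be natural on $X$. Choose generators
$z_1,z_2,\ldots$ of $A$ with $\sum\|z_j\|^2<\infty$, and use them to regard
$X$ as a compact subset of the Hilbert space $\ell^2$. Then $A$ is the closure
of the polynomials, each of which involves only finitely many coordinates.
By naturality, if $\zeta\in\ell^2$ and $|f(\zeta)|\le\|f\|_X$ for all
polynomials $f$, then $\zeta\in X$.

\begin{definition}
For non-empty closed $Y\subseteq X$, let $\widehat Y$ be the set of $a\in X$
such that $|f(a)|\le\|f\|_Y$ for all $f\in A$. Call $Y$ \emph{$A$-convex} iff
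$\widehat Y=Y$.
\end{definition}

The closure of $A|Y$ has maximal ideal space $\widehat Y$, and its \v Silov
boundary lies in $Y$. So Rossi's local maximum principle \cite{Ro} says: if
$W$ is relatively open in $\widehat Y$ and misses $Y$, then on $W$ each
$|f|$, $f\in A$, is bounded by its maximum on the relative boundary of $W$.

\begin{lemma}
\label{lem-arc}
If some non-empty closed $Y\subseteq X$ is not $A$-convex, then $X$ contains
a non-constant continuous path.
\end{lemma}

\begin{proof}
Fix $q_0\in\widehat Y\setminus Y$, and let $3\rho=\dist(q_0,Y)$. Let $m\ge1$
and $\delta=\rho/m$. For $q\in\widehat Y$ with $\|q-q_0\|\le\rho$, apply
Rossi's theorem to the exponentials of continuous linear functionals. We see
that $q$ is in the closed convex hull of the compact set
$\{a\in\widehat Y:\|a-q\|=\delta\}$, so it is the barycenter of a probability
measure $\sigma_q$ on this set. The pairs $(q,\sigma)$ with these properties
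form a compact set, so we may take $q\mapsto\sigma_q$ to be Borel.

Let $(Z_k)$ be the Markov chain which starts at $q_0$, has transition
probabilities $\sigma_q$, and stops as soon as $\|Z_k-q_0\|\ge\rho$. It is a
martingale. If $P$ is the probability that it has stopped by time $m^2$, then
$\mathbb E\|Z_{m^2}-q_0\|^2$ is at least $P\rho^2$. By orthogonality of the
increments it is also at least $(1-P)m^2\delta^2$. Hence it is at least
$\rho^2/2$. If $S=Z_{k+l}-Z_k$, then the conditional expectation of
$\|Z_{k+l+1}-Z_k\|^4$, given the past up to time $k+l$, is at most
$\|S\|^4+6\delta^2\|S\|^2+\delta^4$. Since $\mathbb E\|S\|^2\le l\delta^2$,
induction gives $\mathbb E\|Z_{k+l}-Z_k\|^4\le3l^2\delta^4$.

Define a random path by $\gamma_m(k/m^2)=Z_k$ and linear interpolation. It
lies in the compact closed convex hull of $X$, stays within $\delta$ of $X$,
and satisfies $\mathbb E\|\gamma_m(s)-\gamma_m(t)\|^4\le C|s-t|^2$, with $C$
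independent of $m$. By Kolmogorov's tightness criterion, the laws of the
$\gamma_m$ have a limit point. This is the law of a continuous path $\gamma$
in $X$ with $\mathbb E\|\gamma(1)-\gamma(0)\|^2\ge\rho^2/2$.
\end{proof}

The remaining case is the main one:

\begin{theorem}
\label{thm-trivial}
Assume that $A$ is natural on $X$, that all non-empty closed subsets of $X$
are $A$-convex, and that all dyadic paths in $X$ are constant. Then $A=C(X)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
If there is a non-constant dyadic path, then Theorem \ref{thm-build}, with
$c=1$, gives a natural algebra other than $C(X)$. If there is none, then all
continuous paths are constant as well, so Lemma \ref{lem-arc} and Theorem
\ref{thm-trivial} apply to every natural algebra on $X$.
\end{proof}

Nothing in Section \ref{sec-alg} is used in Sections \ref{sec-meas} and
\ref{sec-berg}.

\section{Some Natural Algebras}
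\label{sec-alg}

Fix $\varphi,x,y,c$ as in Theorem \ref{thm-build}. In this section $\CC^N$ has
the maximum norm, and $B(z,r)$ is an open ball for this norm. For
$g:X\to\CC^N$ and $t\in\DD$, write $g_t=g(\varphi(t))$.

We adjoin generators in stages, as in Cole's method \cite{Co}. As in
\cite{Iz}, non-triviality will be preserved because the new generators are
given a very large range. Here the space must not change, and we use analytic
continuation along $\varphi$ to make up for this.

\begin{definition}
A \emph{branch} is a holomorphic function of modulus at most $1$ on a convex
open subset of some $\CC^N$. Two branches \emph{agree} iff their domains meet
and they are equal on the intersection. A family of branches
$(F_t)_{t\in\DD_j}$ is \emph{coherent} iff $F_s$ and $F_t$ agree for each link
$\{s,t\}$ of order $j$.
\end{definition}

By convexity, two branches agree as soon as they have the same germ at one
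point. So if $F$ and $F''$ both agree with $F'$, and the three domains have a
common point, then $F$ agrees with $F''$. Downward induction gives:

\begin{lemma}
\label{lem-coarsen}
Let $(F_t)_{t\in\DD_J}$ be coherent and $j\le J$. Assume that whenever
$\{s,t\}$ is a link of order in $[j,J)$ with midpoint $m$, the domains of
$F_s,F_m,F_t$ have a common point. Then $(F_t)_{t\in\DD_j}$ is coherent.
\end{lemma}

A \emph{continuation} along a path $\sigma$ in $\CC^N$ is a continuous lift of
$\sigma$ to the space of holomorphic germs. Two continuations along $\sigma$
which coincide at one parameter coincide everywhere.

\begin{lemma}
\label{lem-sweep}
Let $P\subseteq\CC^N$ be bounded, open and convex, $b\in P$, and $\rho>0$.
There is a loop $\sigma:[0,1]\to P$ based at $b$ with the following property.
Suppose that a continuation along $\sigma$ is given, whose germ at each
parameter $u$ extends to a branch on $B(\sigma(u),\rho)$. Then there is a
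branch on $P$ whose germ at $b$ is both the first and the last germ of the
continuation.
\end{lemma}

\begin{proof}
Choose $b_1,\ldots,b_l\in P$ with $P\subseteq\bigcup_iB(b_i,\rho)$. Let
$\sigma$ run out and back along each segment $[b,b_i]$ in turn. By uniqueness,
each round trip restores the first germ. On one outward trip, the parameters
$u$ for which $B(\sigma(u),\rho)$ contains a given $z$ form an interval, on
which the value of the branch at $z$ is locally constant. So these branches
define one branch on the convex set $[b,b_i]+B(0,\rho)$. The $l$ branches thus
obtained have the same germ at $b$. Hence they agree pairwise, and their
domains cover $P$.
\end{proof}

\begin{definition}
\label{def-tight}
Let $g:X\to\CC^N$ be continuous and $r>0$. The triple $(g,r,j)$ is
\emph{tight} iff:
\begin{enumerate}
\item $\|g_s-g_t\|<r$ for all links $\{s,t\}$ of order at least $j$.
\item $|F_0(g(x))-F_1(g(y))|<c$ for every coherent family $(F_t)_{t\in\DD_j}$
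in which $F_t$ has domain $B(g_t,r)$.
\end{enumerate}
\end{definition}

If $g$ is constant, then $(g,1,0)$ is tight. By Lemma \ref{lem-coarsen},
tightness is preserved when $j$ is increased. The next lemma adjoins an
approximate partition of unity. It is essential that $R$ is chosen before
$\eta$.

\begin{lemma}
\label{lem-step}
Let $(g,r,j)$ be tight, with $g:X\to\CC^N$, and let $W_1,\ldots,W_k$ be an
open cover of $X$. Then there is an $R$ such that for each $\eta\in(0,1)$
there is a tight $(g',r',j')$, with $g'=(f,e):X\to\CC^N\times\CC^k$,
satisfying:
\begin{enumerate}
\item $r'\le\min(r/2,\eta/k)$, and $\|f-g\|\le2r$ on $X$.
\item $|e_i|\le R+1$ on $X$, and $|e_i|\le2\eta$ off $W_i$.
\item $|\sum_ie_i-1|\le2\eta$ on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=(h_1,\ldots,h_k)$ be a partition of unity with the closed support of
$h_i$ inside $W_i$, and put $\tilde g=(g,h)$. Increase $j$ so that for all
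links $\{s,t\}$ of order at least $j$, $h_i(\varphi(t))\ne0$ implies
$\varphi(s)\in W_i$. By Montel's theorem, there is a $\tau>0$ such that
Definition \ref{def-tight}(2) still holds when coherence is weakened to
$|F_s-F_t|\le\tau$ on the common domain. Let $R=2+2/\tau$.

Given $\eta$ and $a\in X$, let $P_a$ be the convex open set of all
$(z,w)\in B(g(a),r)\times\CC^k$ such that $|\sum w_i-1|<\eta$, $|w_i|<R$ when
$a\in W_i$, and $|w_i|<\eta$ when $a\notin W_i$. Then $\tilde g(a)\in P_a$,
and $\tilde g_t\in P_{\varphi(s)}$ for all links $\{s,t\}$ of order at least
$j$. We first show:
\begin{itemize}
\item[$(*)$] If $J\ge j$ and $(F_t)_{t\in\DD_J}$ is coherent, where $F_t$ has
domain $P_{\varphi(t)}$, then $|F_0(\tilde g(x))-F_1(\tilde g(y))|<c$.
\end{itemize}
By Lemma \ref{lem-coarsen}, we may assume that $J=j$. Let
$G_t(z)=F_t(z,h(\varphi(t)))$. For a link $\{s,t\}$ of order $j$ and
$z\in B(g_s,r)\cap B(g_t,r)$, the function
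\[
\lambda\mapsto
F_s\bigl(z,\ (1-\lambda)h(\varphi(s))+\lambda h(\varphi(t))\bigr)
\]
is defined and bounded by $1$ for $|\lambda|<R-1$. Its values at $0$ and $1$
are $G_s(z)$ and $G_t(z)$. By the Schwarz lemma these differ by at most
$2/(R-1)\le\tau$, and $(*)$ follows from the choice of $\tau$.

Next we perturb $\tilde g$. Let $\rho=\min(r,\eta)/(8k)$ and $r'=4\rho$.
Choose $J\ge j$ so that $\|\tilde g_s-\tilde g_t\|<\rho$ for links of order at
least $J$, and let $K=\varphi(\DD_J)$. For $a\in K$, let $\sigma_a$ be the
loop given by Lemma \ref{lem-sweep} for $P_a$, $\tilde g(a)$, $\rho$. Choose
$\delta>0$ so that the balls $O_a=\{b\in X:d(a,b)<3\delta\}$, $a\in K$, are
disjoint, $\|\tilde g-\tilde g(a)\|<\rho$ on $O_a$, and $O_a\subseteq W_i$
whenever $a\in W_i$. Put $u_a(b)=\min(1,d(a,b)/\delta)$, and define
\[
g'(b)=\tilde g(b)+\sigma_a(u_a(b))-\tilde g(a)\qquad(b\in O_a),
\]
with $g'=\tilde g$ elsewhere. Then $g'$ is continuous and equals $\tilde g$ on
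$K$. On $O_a$ it is within $\rho$ of $P_a$, so (1)--(3) hold. Choose
$j'\ge J$ so that for all links $\{s,t\}$ of order at least $j'$, we have
$d(\varphi(s),\varphi(t))<\delta$ and $\|g'_s-g'_t\|<\rho$, and each
$\sigma_a$ varies by less than $\rho$ between the parameters
$u_a(\varphi(s))$ and $u_a(\varphi(t))$.

To prove tightness, let $(F_t)_{t\in\DD_{j'}}$ be coherent, where $F_t$ has
domain $B(g'_t,4\rho)$. A \emph{run at} $a\in K$ is a maximal block of
consecutive $t\in\DD_{j'}$ with $d(\varphi(t),a)<2\delta$. For $t$ in this
run, put $u_t=u_a(\varphi(t))$. If $t$ has a neighbor outside the run, then
$u_t=1$. Each run has such a member, since $x$ and $y$ are distinct points of
$K$.

Fix a run at $a$. For $t$ in it, let $T_t$ be the least interval containing
$u_t$ and the $u_s$ for the neighbors $s$ of $t$ in the run. For $u\in T_t$,
the domain of $F_t$ contains $B(\sigma_a(u),2\rho)$. So $F_t$ defines a
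continuation along $\sigma_a|T_t$, and for neighbors $s,t$ these continuations
coincide at $u_t$. By uniqueness, they merge one after another into a single
continuation over the interval $\bigcup_tT_t$. This has two consequences.
First, all the $F_t$ in the run with $u_t=1$ have the same restriction $\Phi$
to $B(\tilde g(a),3\rho)$. Second, if $\varphi(t)=a$ for some $t$ in the run,
then the continuation is defined on all of $[0,1]$. In that case Lemma
\ref{lem-sweep} gives a branch $F_t^*$ on $P_a$ whose germ at $\tilde g(a)$ is
that of $F_t$ and also that of $\Phi$.

For $t\in\DD_{j'}$, define a branch $H_t$ on $B(\tilde g_t,2\rho)$ by
restricting the $\Phi$ of its run if $t$ is in a run, and by restricting $F_t$
otherwise. This family is coherent: for two neighbors in a common run we have
restricted the same $\Phi$, and for any other neighbors $s,t$, the branches
$H_s,H_t$ are restrictions of $F_s,F_t$. By Lemma \ref{lem-coarsen},
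$(H_t)_{t\in\DD_J}$ is coherent. For $t\in\DD_J$ we have $\varphi(t)\in K$, so
$F_t^*$ is defined, and it agrees with $H_t$. For a link $\{s,t\}$ of order
$J$, the point $\tilde g_t$ is in the domains of $F_s^*,H_s,H_t,F_t^*$, so
$F_s^*$ agrees with $F_t^*$. Now $(*)$ yields
\[
|F_0(g'(x))-F_1(g'(y))|=|F_0^*(\tilde g(x))-F_1^*(\tilde g(y))|<c .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-build}]
Starting from a constant map, construct tight triples $(g^n,r_n,j_n)$, with
$g^n:X\to\CC^{N_n}$, as follows. At stage $n$, cover $X$ by non-empty open
sets $W_1,\ldots,W_k$ of diameter less than $1/n$, on each of which $g^n$
varies by at most $r_n$. Obtain $R$ from Lemma \ref{lem-step}. Let
$L=2\sup\|g^n\|+8r_n$. Choose first $m\ge1$ and then $\eta<1/(12k)$ so that
\[
2k\max\{(R+5)(9r_n)^m,\ 6\eta L^m\}\le(10r_n)^m .
\]
The lemma, with this $\eta$, gives the next triple.

Each coordinate converges uniformly, since a coordinate of $g^n$ moves by at
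most $4r_n$ in all later steps together. Let $A$ be the closed algebra
generated by $1$ and the limits $w_1,w_2,\ldots$. The limits $e_1,\ldots,e_k$
of the coordinates adjoined at stage $n$ satisfy
\[
|e_i|\le R+5,\qquad |e_i|\le6\eta<\frac1{2k}\mbox{ off }W_i,\qquad
\Bigl|\sum_ie_i-1\Bigr|<\frac12 .
\]
So for each character $\zeta$ of $A$, there is an $i$ with
$|\zeta(e_i)|\ge1/(2k)$. If $\zeta$ is evaluation at $b$, then $b\in W_i$, and
$e_i$ separates $b$ from every point at distance at least $1/n$. Thus $A$
separates points. For general $\zeta$, pick $a_n\in W_i$. If $l\le N_n$, then
$|w_l-w_l(a_n)|$ is at most $9r_n$ on $W_i$ and at most $L$ on $X$. Hence
\[
|\zeta(w_l)-w_l(a_n)|^m\le2k\,\|e_i\,(w_l-w_l(a_n))^m\|\le(10r_n)^m .
\]
It follows that $\zeta$ is evaluation at any limit point of the $a_n$, so $A$
is natural.

Finally, let $f$ be a polynomial. For large $n$, tightness gives
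$|f(g^n(x))-f(g^n(y))|\le cS_n$, where $S_n$ is the supremum of $|f|$ on the
$r_n$-neighborhood of $g^n(X)$. Letting $n\to\infty$ proves the required
inequality for $f(w_1,w_2,\ldots)$, and hence for all of $A$.
\end{proof}

\section{Lifts of Measures}
\label{sec-meas}

In this section and the next, $A$ is natural on $X\subseteq\ell^2$, and all
non-empty closed subsets of $X$ are $A$-convex. Norms and balls $B(a,r)$ now
refer to $\ell^2$. We identify $\CC^N$ with the span of the first $N$
coordinates, and $\pr$ is the orthogonal projection onto it.

We shall lift an annihilating measure to a compact space of sequences of
finer and finer graphs. A lift for which the graphs are as small as possible
will give the relations needed in Lemma \ref{lem-get-path}.

\begin{definition}
\label{def-scale}
A \emph{scale} consists of an $\eps>0$, a finite $V\subseteq X$, an integer
$N$, a bounded pseudoconvex open $U\subseteq\CC^N$, and finitely many points
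$a_i\in X$ and polynomials $f_i$ on $\CC^N$, such that:
\begin{enumerate}
\item $X\subseteq\bigcup_{v\in V}B(v,\eps)$, and $\|x-\pr\,x\|<\eps$ for
$x\in X$.
\item $U$ contains the polynomial hull of $\pr\,X$.
\item For each $z\in U$, there is an $i$ with $z\in B(a_i,\eps)$ and
$|f_i(z)|>1$.
\item $|f_i|<1/2$ on $U\setminus B(a_i,\eps)$, for each $i$.
\end{enumerate}
For $v\in V$, let $D_v=B(v,12\eps)\cap\CC^N$ and $D_v^\circ=B(v,4\eps)\cap U$.
Call $v,w\in V$ \emph{near} iff $\|v-w\|<24\eps$.
\end{definition}

Note that the $D_v^\circ$ cover $U$, by (1) and (3).

\begin{lemma}
For each $\eps>0$, there are scales with this $\eps$ and with $N$ arbitrarily
large.
\end{lemma}

\begin{proof}
For $a\in X$, $A$-convexity gives a polynomial $f$ with $|f(a)|>1$ and
$|f|<1/2$ on $X\setminus B(a,\eps)$. By compactness, finitely many such pairs
$a_i,f_i$ satisfy (3) and (4) with $U$ replaced by an open neighborhood $O$ of
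$X$ in $\ell^2$. For large $N$, the hull of $\pr\,X$ lies in $O$. Otherwise,
since all these hulls lie in the compact set
$\{\zeta:\forall j\ |\zeta_j|\le\|z_j\|_X\}$, we would get a limit point
$\zeta\notin O$ with $|f(\zeta)|\le\|f\|_X$ for all polynomials $f$, contrary
to naturality. Let $U\subseteq O\cap\CC^N$ be an open polynomial polyhedron
containing the hull.
\end{proof}

\begin{definition}
\label{def-graph}
A \emph{graph over} a scale is a non-empty set $G$, connected by a reflexive
symmetric relation $\sim$, with a labelling $\pi:G\to V$ such that:
\begin{enumerate}
\item If $g\sim g'$, then $\pi g$ is near $\pi g'$; if also $\pi g=\pi g'$,
then $g=g'$.
\item If $g\sim g'\sim g''$ and $\pi g$ is near $\pi g''$, then $g\sim g''$.
\end{enumerate}
$\GG$ is the set of isomorphism types of such graphs with a root $o\in G$.
\end{definition}

The labelling is one-to-one on the neighbors of each vertex. So a walk from a
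given vertex is determined by its labels, and a ball of radius $l$ has at most
$|V|^l$ vertices. Give $\GG$ the topology of local convergence \cite{BS}, in
which two rooted graphs are close iff large balls about their roots are
isomorphic. Then $\GG$ is compact, metrizable and zero-dimensional.

\begin{definition}
An \emph{outer section} is a bounded function $F(G,o;z)$, defined for
$(G,o)\in\GG$ and $z\in D_{\pi o}$, which is Borel in $(G,o)$, is holomorphic
in $z$, and satisfies
\[
F(G,g;z)=F(G,g';z)\quad\mbox{whenever $g\sim g'$ and both sides are defined.}
\]
An \emph{inner section} is defined in the same way with $D^\circ_{\pi o}$ in
place of $D_{\pi o}$, except that it must be jointly continuous and need not
be bounded.
\end{definition}

The following is proved in Section \ref{sec-berg}.

\begin{lemma}
\label{lem-approx}
Let $F$ be an outer section and $m$ a finite positive Borel measure on $\GG$.
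Then there are inner sections $F_i$ such that:
\begin{enumerate}
\item For $m$-almost all $(G,o)$, $F_i(G,o;z)\to F(G,o;z)$ for all
$z\in D^\circ_{\pi o}$.
\item For $v\in V$ and compact $K\subseteq D_v^\circ$, the $F_i(G,o;z)$ are
uniformly bounded for $\pi o=v$ and $z\in K$.
\end{enumerate}
\end{lemma}

Now fix a sequence of scales, whose data we mark with a subscript $n$. We
require that $N_n$ increase, that $\eps_{n+1}\le\eps_n/24$, and that $\pr_n$
map the closed $12\eps_{n+1}$-neighborhood of $X$ into $U_n$. Choose
$c_n:V_{n+1}\to V_n$ with $\|c_nv-v\|<\eps_n$. Then $c_n$ preserves nearness,
and
\begin{equation}
\label{eq-nest}
\pr_n(\overline{D_v})\mbox{ is a compact subset of }D^\circ_{c_nv}
\qquad(v\in V_{n+1}).
\end{equation}
A \emph{morphism} from a rooted graph over scale $n+1$ to one over scale $n$
is a map which preserves the root and $\sim$, and changes labels by $c_n$.
There is at most one morphism between two given rooted graphs.

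The next operation is a version of Stallings folding \cite{St}. Let $G$ be a
graph over scale $n+1$, and put $\lambda=c_n\circ\pi$. Let $\approx$ be the
least relation on $G$ which contains $\sim$ and is closed under the rule
\[
\mbox{if $g\approx g'\approx g''$ and $\lambda g$ is near $\lambda g''$, then
$g\approx g''$.}
\]
It is symmetric, and it relates only vertices whose $\lambda$-labels are near.
Identify $g$ with $g'$ when $g\approx g'$ and $\lambda g=\lambda g'$. By the
rule, this is an equivalence relation, and $\approx$ is invariant under it.
The quotient, with $\approx$ and $\lambda$, is a graph $G^\flat$ over scale
$n$, which we root at the class $[o]$. The quotient map is a surjective
morphism. By Definition \ref{def-graph}, every morphism $G\to H$ factors
through a map $G^\flat\to H$ preserving roots, labels and adjacency. The map
$(G,o)\mapsto(G^\flat,[o])$ is Borel: if two vertices are named by the labels
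of walks from $o$, then it is an open condition that they are related by
$\approx$.

Let $\ZZ\subseteq\prod_n\GG_n$ be the set of sequences $\bG=(G_n,o_n)_n$ such
that there is a morphism $G_{n+1}\to G_n$ for each $n$. A morphism exists iff
it exists on every ball about the root, so $\ZZ$ is compact. Put
$\xi(\bG)=\lim_n\pi o_n$. Then $\xi:\ZZ\to X$ is continuous, and
$\|\xi(\bG)-\pi o_n\|\le2\eps_n$. For a section $F$ at scale $n$, let
\[
F^\sharp(\bG)=F(G_n,o_n;\pr_n\xi(\bG)).
\]
The last argument stays in a compact subset of $D^\circ_{\pi o_n}$. Thus
$F^\sharp$ is continuous if $F$ is inner, and is bounded and Borel if $F$ is
outer.

\begin{definition}
Let $\mu$ be a complex measure on $X$ which annihilates $A$. Then $\NN(\mu)$
is the set of complex measures $\nu$ on $\ZZ$ such that $\xi_*\nu=\mu$,
$\|\nu\|\le\|\mu\|$, and $\int F^\sharp\,d\nu=0$ for all inner sections $F$ at
all scales.
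\end{definition}

\begin{lemma}
\label{lem-lifts}
$\NN(\mu)$ is non-empty and weak$^*$ compact. If $\nu\in\NN(\mu)$, then
$\int F^\sharp\,d\nu=0$ for all outer sections $F$ as well.
\end{lemma}

\begin{proof}
Compactness is clear, and the last assertion follows from Lemma
\ref{lem-approx} and dominated convergence.

For $v\in V_n$, let $\Gamma_v$ be the component of $v$ in the graph of the
nearness relation on $V_n$, with the identity labelling. The sequences
$(\Gamma_{v_n},v_n)_n$ with $c_nv_{n+1}=v_n$ form a compact set
$\mathcal T\subseteq\ZZ$. We have $\xi(\mathcal T)=X$. Indeed, given $x$ and
$m$, choose $v_m$ within $\eps_m$ of $x$; its images $v_n$, for $n\le m$, are
within $2\eps_n$ of $x$, and K\"onig's lemma applies. By the Hahn--Banach
theorem, there is a $\nu$ on $\mathcal T$ with $\xi_*\nu=\mu$ and
$\|\nu\|=\|\mu\|$. If $F$ is an inner section at scale $n$, then the functions
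$F(\Gamma_v,v;\cdot)$ define a single holomorphic function $f$ on $U_n$. By
the Oka--Weil theorem, $f\circ\pr_n\in A$. So
$\int F^\sharp\,d\nu=\int f\circ\pr_n\,d\mu=0$.
\end{proof}

\begin{lemma}
\label{lem-minimal}
There is a $\nu\in\NN(\mu)$ such that for $|\nu|$-almost all $\bG$, we have
$G_n=G_{n+1}^\flat$, as rooted graphs, for all $n$.
\end{lemma}

\begin{proof}
Call a finite word in $V_n$ \emph{readable} in $(G,o)\in\GG_n$ iff it lists
the labels of a walk from $o$, and \emph{closed} iff this walk also ends at
$o$. Give the words positive weights with sum $1$. Let $s_n(G,o)$ be the
total weight of the readable words plus that of the closed words; this is
continuous on $\GG_n$. If a map $G\to H$ preserves roots, labels and
adjacency, then $s_n(G)\le s_n(H)$. If equality holds, then the map is an
isomorphism. Indeed, it is onto on vertices and edges because the readable
words are the same. If $g,g'$ have the same image, then a walk from $o$ to $g$
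followed by a walk from $g'$ to $o$ spells a word closed in $H$. This word is
then closed in $G$, which forces $g=g'$.

Let $S(\bG)=\sum_n2^{-n}s_n(G_n,o_n)$. The function $\nu\mapsto\int S\,d|\nu|$
is weak$^*$ lower semicontinuous, so it has a minimizer $\nu\in\NN(\mu)$.

Let $\Phi_n:\ZZ\to\ZZ$ replace $G_n$ by $G_{n+1}^\flat$. By the factorization
noted above, $\Phi_n$ is well defined, and $S\circ\Phi_n\le S$, with equality
only where $G_n=G_{n+1}^\flat$. Also $\xi\circ\Phi_n=\xi$. We claim that
$(\Phi_n)_*\nu\in\NN(\mu)$. Only the inner sections $F$ at scale $n$ need
checking. By (\ref{eq-nest}),
\[
F'(G,o;z)=F(G^\flat,[o];\pr_nz)
\]
is an outer section at scale $n+1$, and $F^\sharp\circ\Phi_n=(F')^\sharp$. So
the claim follows from Lemma \ref{lem-lifts}. Now
\[
\int S\,d|\nu|\le\int S\,d|(\Phi_n)_*\nu|\le\int S\circ\Phi_n\,d|\nu|
\le\int S\,d|\nu| ,
\]
so $S\circ\Phi_n=S$ almost everywhere.
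\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-trivial}]
Let $\mu$ annihilate $A$, and take $\nu$ from Lemma \ref{lem-minimal}. Fix a
$\bG$ with $G_n=G_{n+1}^\flat$ for all $n$. Let $Y$ be the inverse limit of
the sets $G_n$. The bonding maps are onto, so $Y$ projects onto each $G_n$.
For $y\in Y$, put $\xi(y)=\lim_n\pi y_n$; this is within $2\eps_n$ of
$\pi y_n$. Let $E_n=\{(y,y'):y_n\sim y'_n\}$. On $E_n$ we have
$\|\xi(y)-\xi(y')\|\le28\eps_n$. Moreover, $(y,y')\in E_n$ iff
$y_{n+1}\approx y'_{n+1}$. A derivation of the latter from $\sim$ gives a
derivation as in Lemma \ref{lem-get-path}(2), once its intermediate vertices
are lifted to $Y$.

Since all dyadic paths are constant, that lemma shows that $\xi(y)=\xi(y')$
whenever $(y,y')\in E_1$. As $G_1$ is connected, $\xi$ is constant on $Y$.
Hence every label occurring in $G_n$ is within $2\eps_n$ of $\xi(\bG)$.

Let $\chi\in C(X)$. Order $V_n$ linearly, and let $F_n(G,o;z)=\chi(v)$, where
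$v$ is the first element of $V_n$ which occurs as a label in $G$. This is an
outer section, so $\int F_n^\sharp\,d\nu=0$. We have just seen that
$F_n^\sharp\to\chi\circ\xi$ almost everywhere. Therefore $\int\chi\,d\mu=0$.
So $\mu=0$, and $A=C(X)$.
\end{proof}

\section{Bergman Kernels}
\label{sec-berg}

It remains to prove Lemma \ref{lem-approx}. We attach a Stein manifold to each
graph, and show that its Bergman kernel depends continuously on the graph.
Fix a scale, and put $\Delta=|V|$. Write $|g-g'|$ for graph distance.

Given $G$, take a copy $D_g$ of $D_{\pi g}$ for each $g\in G$; call it a
\emph{sheet}. When $g\sim g'$, identify the points of $D_g$ and $D_{g'}$
which lie over the same point of $\CC^N$. This is transitive by Definition
\ref{def-graph}(2). Non-adjacent sheets remain disjoint, so the result is a
Hausdorff complex manifold $\mathcal R$ with a local biholomorphism
$p:\mathcal R\to\CC^N$. Let $t_g=\|p-\pi g\|$ on $D_g$ and $t_g=12\eps$
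elsewhere, and let $t=\min_gt_g$. On each sheet, $t$ is $1$-Lipschitz.

A \emph{cap} is a pair $(W,i)$, where $W$ is contained in some sheet,
$p(W)=B(a_i,2\eps)\cap\CC^N$, and $t\ge4\eps$ on $W$. Each sheet meets only
finitely many caps. Let $\Omega$ be the set of $q\in\mathcal R$ such that
\[
p(q)\in U,\qquad t(q)<8\eps,\qquad
|f_i(p(q))|<1\mbox{ for all caps $(W,i)$ with }q\in W .
\]
By Definition \ref{def-scale}(4), the part of $p^{-1}(U)$ removed by a cap is
relatively closed, so $\Omega$ is open. Put $\Omega_g=\Omega\cap D_g$. It
contains the copy of $D^\circ_{\pi g}$, where $t<4\eps$, and it is determined
by the ball of radius $2$ about $g$.

Fix a smooth $\beta:\RR\to[0,1]$ which is $1$ on $(-\infty,9\eps]$ and $0$ on
$[10\eps,\infty)$. Then $\rho_g=\beta(t_g)/\sum_h\beta(t_h)$ is a smooth
partition of unity on $\Omega$. Let $\kappa=\log(2\Delta)$. A \emph{slow}
function is one of the form $\theta=\sum_g\theta_g\rho_g$, with real
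$\theta_g$ satisfying $|\theta_g-\theta_{g'}|\le\kappa$ for $g\sim g'$. On
$\Omega_g$ we have $\theta-\theta_g=\sum_{h\sim g}(\theta_h-\theta_g)\rho_h$.
So $|\theta-\theta_g|\le\kappa$ there, and the first and second derivatives of
$\theta$ have bounds depending only on the scale. Hence we may fix an $M$,
independent of $G$, such that for all slow $\theta$:
\begin{equation}
\label{eq-hess}
\mbox{the complex Hessian of $M\|p\|^2+2\theta$ is at least }
\max(1,16\sup|\dbar\theta|^2)\,I .
\end{equation}

\begin{lemma}
$\Omega$ is a Stein manifold.
\end{lemma}

\begin{proof}
Let $\psi_U\ge0$ be a smooth plurisubharmonic exhaustion of $U$. Let $\gamma$
be smooth, convex and non-decreasing on $[0,1)$, zero on $[0,1/4]$, and
unbounded. For a cap $(W,i)$, let $b_{W,i}=\gamma(|f_i\circ p|^2)$ on
$W\cap\Omega$, and $0$ on the rest of $\Omega$. By Definition
\ref{def-scale}(4), this is smooth and plurisubharmonic. Fix $o\in G$, and
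let $\theta$ be slow with $\theta_g=\kappa|g-o|$. Then
\[
\psi=\psi_U\circ p+\sum b_{W,i}+M\|p\|^2+2\theta
\]
is strictly plurisubharmonic. We show that it is an exhaustion.

A sublevel set of $\psi$ lies in finitely many of the compact sets
$\{t_g\le8\eps\}$. Let $q$ be in its closure. Then $p(q)\in U$, $t(q)\le8\eps$,
and $|f_i(p(q))|<1$ for all caps containing $q$. Suppose that
$t(q)=t_g(q)=8\eps$. Choose $i$ for $p(q)$ by Definition \ref{def-scale}(3).
The ball $B(a_i,2\eps)\cap\CC^N$ lies within $3\eps$ of $p(q)$, so it has a
copy $W\subseteq D_g$, on which $t\ge5\eps$. Then $(W,i)$ is a cap containing
$q$, and $|f_i(p(q))|>1$, a contradiction. So $q\in\Omega$.
\end{proof}

We use H\"ormander's theorem \cite{Ho} in the following form (see \cite{De},
Th\'eor\`eme 4.1, and multiply by $dp_1\wedge\cdots\wedge dp_N$). Norms and
volume on $\Omega$ are pulled back by $p$.

\begin{theorem}[H\"ormander]
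If $\psi$ is smooth on $\Omega$ with complex Hessian at least $aI$, where
$a>0$, and $\alpha$ is a $\dbar$-closed $(0,1)$-form with
$\int|\alpha|^2e^{-\psi}<\infty$, then $\dbar w=\alpha$ has a solution with
$\int|w|^2e^{-\psi}\le a^{-1}\int|\alpha|^2e^{-\psi}$.
\end{theorem}

From now on, norms and inner products of functions are those of
$H=L^2(\Omega,e^{-M\|p\|^2})$, and $P$ is the orthogonal projection onto the
holomorphic functions in $H$. The next estimate is of a well-known type;
compare Delin \cite{Del} and Berndtsson and Charpentier \cite{BC}.

\begin{lemma}
\label{lem-weights}
Let $\theta$ be slow and bounded, and let $f\in H$. Then:
\begin{enumerate}
\item $\|e^\theta Pf\|\le3\|e^\theta f\|$.
\item $\|e^\theta(f-Pf)\|\le4\|e^\theta\dbar f\|$, if $f$ is smooth and
$\dbar f$ is square integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=Pf$. Solve $\dbar w=2e^{2\theta}u\,\dbar\theta$ with the weight
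$M\|p\|^2+2\theta$. By (\ref{eq-hess}),
$\|e^{-\theta}w\|\le\frac12\|e^\theta u\|$. The function $e^{2\theta}u-w$ is
holomorphic and in $H$, so it is orthogonal to $f-u$. Hence
\[
\tfrac12\|e^\theta u\|^2\le|\langle u,e^{2\theta}u-w\rangle|
=|\langle f,e^{2\theta}u-w\rangle|\le\tfrac32\|e^\theta f\|\,\|e^\theta u\| ,
\]
which gives (1). For (2), solve $\dbar w=\dbar f$ with the weight
$M\|p\|^2-2\theta$, so that $\|e^\theta w\|\le\|e^\theta\dbar f\|$. Then
$f-Pf=w-Pw$, and (1) applies to $w$.
\end{proof}

Let $(G,o)\in\GG$ and $z\in D^\circ_{\pi o}$, regarded as a point of
$\Omega_o$. Below, constants depend only on the scale and on a compact subset
of $D^\circ_{\pi o}$ containing $z$. Averaging over a small ball about $z$ in
$D^\circ_{\pi o}$ gives an $\omega_z\in H$, supported in this ball and
independent of $G$, such that $\|\omega_z\|\le C$ and
$\langle f,\omega_z\rangle=f(z)$ for $f$ holomorphic on $\Omega_o$. Then
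$k=P\omega_z$ is the Bergman kernel at $z$; that is,
$(Pf)(z)=\langle f,k\rangle$ for $f\in H$.

\begin{lemma}
\label{lem-kernel}
For bounded measurable $f$ on $\Omega$, the integral
$Tf(z)=\langle f,k\rangle$ converges absolutely and is holomorphic in $z$, and
$|Tf(z)|\le C\sup|f|$. Moreover:
\begin{enumerate}
\item If $f$ is bounded and holomorphic, then $Tf(z)=f(z)$.
\item Let $1\le l<L$, and let $(G,o)$ and $(G',o')$ have isomorphic balls of
radius $L+5$. Let $f,f'$ be bounded by $1$ on $\Omega,\Omega'$, and equal on
$\Omega_g$ whenever $|g-o|\le l$. Then
$|Tf(z)-T'f'(z)|\le C(2^{-l}+\Delta^{l/2}2^{-L/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem-weights}(1), with $\theta_h=\kappa\min(|h-o|,|g-o|)$, shows
that the norm of $k$ on $\Omega_g$ is at most $C(2\Delta)^{-|g-o|}$. The
$\Omega_g$ have bounded volume, and at most $\Delta^l$ vertices are at
distance $l$ from $o$. So on $\bigcup_{|g-o|\ge l}\Omega_g$, both the $L^1$
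and the $L^2$ norm of $k$ are at most $C2^{-l}$.

Let $\chi_L=\sum_{|g-o|\le L}\rho_g$. It is $1$ on $\Omega_g$ when $|g-o|<L$,
and $0$ on $\Omega_g$ when $|g-o|>L+1$. So $\dbar\chi_L$ is uniformly bounded,
and it vanishes off the $\Omega_g$ with $|g-o|\in\{L,L+1\}$. The decay of $k$
shows that $P(\chi_Lf)\to Tf$ locally uniformly on $D^\circ_{\pi o}$, which
proves the first assertion.

For (1), the function $\chi_Lf-P(\chi_Lf)$ is holomorphic on $\Omega_o$. Apply
Lemma \ref{lem-weights}(2) with $\theta_h=-\kappa\min(|h-o|,L)$. The value of
this function at $z$ is then at most
$C(2\Delta)^{-L}\Delta^{(L+1)/2}\sup|f|$ in modulus, and this tends to $0$.

For (2), identify the parts of $\Omega$ and $\Omega'$ with $|g-o|\le L+2$.
Then $\chi_Lk$ is a smooth function on $\Omega'$, and
$\|\dbar(\chi_Lk)\|\le C2^{-L}$. By Lemma \ref{lem-weights}(2) with
$\theta=0$,
\[
\langle\chi_Lk,k'\rangle=\langle P'(\chi_Lk),\omega_z\rangle
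=\langle k,\omega_z\rangle+O(2^{-L})=\|k\|^2+O(2^{-L}).
\]
Likewise, $\langle\chi_Lk',k\rangle=\|k'\|^2+O(2^{-L})$. Expanding the square,
we get $\|\chi_L^{1/2}(k-k')\|^2\le C2^{-L}$. Now use the Cauchy--Schwarz
inequality on $\bigcup_{|g-o|\le l}\Omega_g$, and the decay of $k$ and $k'$
outside this set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-approx}]
We may assume that $|F|\le1$. Moving the root to the end of the walk with a
given word of labels is a continuous map, defined on a clopen subset of $\GG$.
Let $m^*$ be a finite measure obtained by summing the images of $m$ under
these countably many maps, with positive weights.

On the clopen set where $\pi o=v$, the map $(G,o)\mapsto F(G,o;\cdot)$ is
Borel into the compact metrizable space of holomorphic functions on $D_v$
bounded by $1$, with the topology of locally uniform convergence. Since $\GG$
is zero-dimensional, this map is the limit $m^*$-almost everywhere of locally
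constant maps $(G,o)\mapsto E_i(G,o;\cdot)$ into the same space. Define, on
the manifold $\Omega$ of $G$,
\[
f_i^G=\sum_g\rho_g\,E_i(G,g;p),\qquad\mbox{and let}\qquad
F_i(G,o;z)=Tf_i^G(z).
\]
Then $|f_i^G|\le1$, so the $F_i$ satisfy the required bounds. Neither
$\Omega$, nor $f_i^G$, nor the Bergman kernel at a point of $\Omega$ depends
on the root. So $F_i$ satisfies the compatibility condition for a section.
For fixed $i$, the restriction of $f_i^G$ to $\Omega_g$ is determined by a
ball of fixed radius about $g$. So $F_i$ is jointly continuous by Lemma
\ref{lem-kernel}(2), and it is an inner section.

For $m$-almost all $(G,o)$, we have $E_i(G,g;\cdot)\to F(G,g;\cdot)$ for every
$g\in G$. For these graphs, $f_i^G$ converges pointwise to the bounded
holomorphic function on $\Omega$ which equals $F(G,g;p)$ on $\Omega_g$. By
dominated convergence and Lemma \ref{lem-kernel}(1),
$F_i(G,o;z)\to F(G,o;z)$.
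\end{proof}

\section{Remarks and Examples}
\label{sec-ex}

We do not know whether two points in the same Gleason part of a separable
uniform algebra must be joined by a dyadic path in its maximal ideal space;
this would be the converse of Theorem \ref{thm-build}. We also leave open
whether a union of two closed rigid subspaces is rigid, and whether the
algebra in Theorem \ref{thm-build} can be finitely generated whenever $X$ is
finite-dimensional.

Since continuous maps preserve dyadic paths, Theorem \ref{thm-main} gives at
once:

\begin{corollary}
\label{cor-prod}
Countable products of rigid spaces are rigid. If $X$ maps continuously to a
rigid space, and all non-empty fibers are rigid, then $X$ is rigid.
\end{corollary}

Recall that a continuum is \emph{tree-like} iff it has arbitrarily fine finite
open covers whose nerves are trees. The following proves Corollary
\ref{cor-main}(1).

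\begin{proposition}
Any two points of a tree-like continuum $X$ are joined by a dyadic path.
\end{proposition}

\begin{proof}
Take such covers $\mathcal U_n$ with mesh tending to $0$, where
$\mathcal U_1=\{X\}$. Choose $\delta_n>0$ and, for each $a\in X$, a set
$U_n(a)\in\mathcal U_n$ containing the $\delta_n$-ball about $a$. Let
$E_n=\{(a,b):U_n(a)\cap U_n(b)\ne\emptyset\}$. Given $(a,b)\in E_n$, take a
chain from $a$ to $b$ with steps less than $\min(\delta_n,\delta_{n+1})$. Its
steps lie in $E_n\cap E_{n+1}$. If the chain has an interior point, then it
has one whose two neighbors are $E_n$-related. Otherwise the chain would give
a non-backtracking walk of length at least $2$ in the nerve, with equal or
adjacent ends, which is impossible in a tree. Deleting such points one at a
time derives $(a,b)$, so Lemma \ref{lem-get-path} applies.
\end{proof}

A plane continuum with empty interior and connected complement is tree-like
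(Bing \cite{Bi}). So the plane sets in Izzo's question are rigid iff they are
totally disconnected.

To obtain rigid continua, we first block a single pair of points.

\begin{example}
\label{ex-block}
There is a continuum $B$ with points $b_0,b_1$ which are not joined by a
dyadic path. $B$ may be taken to be one-dimensional, or else to be of trivial
shape and of dimension at most two.
\end{example}

\begin{proof}
Let $H_0,H_1$ be disjoint closed unit hemispheres, with $b_i$ on the boundary
circle of $H_i$. Form $B_m$ by joining $b_0$ to $b_1$ by a segment $I_m$ of
length $\ell_m$, where $\ell_0=2\pi$ and $\ell_{m+1}=3\ell_m+4\pi$. Let $d_m$
be the path metric. Map $B_{m+1}$ onto $B_m$ by the identity on $H_0\cup H_1$,
sending $I_{m+1}$ at unit speed along $I_m$, once around $\partial H_1$, back
along $I_m$, once around $\partial H_0$, and along $I_m$ again. The boundary
circles are geodesics, so this map preserves all distances which are at most
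$1$. Let $B$ be the inverse limit. It has trivial shape, since each $B_m$ is a
contractible polyhedron.

Suppose that $\varphi$ is a dyadic path from $b_0$ to $b_1$. Choose $j$ so
that in $B_0$, its increments over links of order at least $j$ are at most
$1/2$. Fix $m$. In $B_m$, the same bound holds for links of sufficiently high
order. If it holds for both halves of a link of order at least $j$, then the
increment over that link is at most $1$. It is therefore equal to the
increment in $B_0$, and so is at most $1/2$. By downward induction the bound
holds in $B_m$ at order $j$, so $\ell_m\le2^{j-1}$. This is false for large
$m$.

For the one-dimensional version, replace each $H_i$ by its boundary circle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}(2) and (3)]
Take $B$ from Example \ref{ex-block}. Let $X_0=[0,1]$. Given $X_k$ and a
continuous $u_k:X_k\to\RR$, let $X_{k+1}\subseteq X_k\times B$ be
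\[
(\{u_k\le0\}\times\{b_0\})\ \cup\ (\{u_k=0\}\times B)\ \cup\
(\{u_k\ge0\}\times\{b_1\}).
\]
The projection onto $X_k$ is surjective, and each fiber is a point or a copy
of $B$. So the inverse limit $X$ is a continuum. Fix a countable base for each
$X_l$ as it is constructed. By bookkeeping, arrange that for any two basic
sets in $X_l$ with disjoint closures, there is a $k\ge l$ such that $u_k$ is
negative over the first closure and positive over the second. Then any two
distinct points of $X$ have $B$-coordinates $b_0$ and $b_1$ at some stage, so
no dyadic path joins them. By Theorem \ref{thm-main}, $X$ is rigid.

If $B$ is one-dimensional, we may inductively choose $u_k$ with a zero set of
dimension at most $0$, since disjoint closed sets in a one-dimensional space
have such a separator. Then each $X_k$ is one-dimensional, and so is $X$. The
powers $X^n$, for $1\le n\le\infty$, are rigid by Corollary \ref{cor-prod}.
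They have dimension $n$, since multiplying a compact metric space by a
one-dimensional one raises its dimension by one (Hurewicz \cite{Hu}).

If $B$ has trivial shape and dimension at most two, then each $X_k$ is
finite-dimensional. A surjection between finite-dimensional compacta whose
fibers have trivial shape is a shape equivalence (Sher \cite{Sh}). Hence each
$X_k$ has trivial shape, and so does $X$.
\end{proof}

\end{document}
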